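\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\asrk}{\operatorname{asrk}}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\CAT}{{\rm CAT}}

\begin{document}

\title[Lattices and the asymptotic rank]{Higher rank lattices and the asymptotic rank of Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study isometric actions of cocompact lattices in simple groups of rank at least two on arbitrary Hadamard spaces. Our main theorem says that the orbit metric agrees, up to a sublinear error, with a constant multiple of the metric of the associated symmetric space or building $X$. On a Hadamard space of finite asymptotic rank the action therefore either fixes a point, possibly at infinity, or has quasi-isometrically embedded orbits. The first alternative holds whenever the asymptotic rank is less than the rank of $X$ or the dimension is less than the dimension of $X$.
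\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be a local field of characteristic different from $2$ and let $G$ be the group of $k$-points of a connected, simply connected, almost $k$-simple algebraic group of $k$-rank $n\geq 2$. Let $X$ be the symmetric space or Bruhat--Tits building of $G$, let $o\in X$, and let $\Gamma<G$ be a cocompact lattice. This notation is kept throughout. The superrigidity theorem of Margulis \cite{Margulis} describes the actions of $\Gamma$ on symmetric spaces and Bruhat--Tits buildings. The geometric superrigidity problem asks how much of this description survives for actions on a general Hadamard space $Y$, that is, a complete $\CAT(0)$-space. For singular $Y$ a basic part of the problem has, to our knowledge, remained open: must an action without fixed point in $Y\cup\partial Y$ be proper, for instance when $Y$ is a finite-dimensional polyhedral complex? In this article we answer this question, and we determine the large scale geometry of the orbits of every action.

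The natural finiteness condition on $Y$ is expressed by an invariant due to Wenger \cite{Wenger}. Gromov--Hausdorff limits of sequences $(Y_j,r_j^{-1}d)$, with $Y_j\subset Y$ and $r_j\to\infty$, are called asymptotic subsets of $Y$.

\begin{defn}
The asymptotic rank $\asrk(Y)$ is the supremum of the integers $m\geq 0$ such that some compact subset of $\R^m$ of positive measure has a biLipschitz copy in an asymptotic subset of $Y$.
\end{defn}

It is finite for Hadamard spaces which are proper and cocompact. It is also bounded above by the geometric dimension $\gdim(Y)$, the supremum of the topological dimensions of the compact subsets of $Y$. See Section~\ref{sec:prelim}.

Our main result needs no hypothesis on the Hadamard space at all.

\begin{thm}\label{thm:main}
Let $\Gamma$ act by isometries on a Hadamard space $Y$. Then there exists $\lambda\geq 0$ such that for every $y\in Y$
\begin{equation}\label{eq:main}
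 \lim_{\gamma\to\infty}\frac{d(y,\gamma y)}{d(o,\gamma o)}=\lambda.
\end{equation}
In particular, the translation length of every $\gamma\in\Gamma$ on $Y$ is $\lambda$ times its translation length on $X$.
\end{thm}

We call $\lambda$ the stretch factor of the action. If $\lambda>0$ then the orbit maps are quasi-isometric embeddings. The theorem fails in rank one, as two different hyperbolic structures on a closed surface show. It also fails without the curvature assumption, as one sees from the $G$-invariant Finsler metrics on a symmetric space.

Our second theorem describes the case $\lambda=0$. An action is said to have almost fixed points if for every finite set $S\subset\Gamma$ and every $\varepsilon>0$ some point is moved less than $\varepsilon$ by all elements of $S$.

\begin{thm}\label{thm:dichotomy}
Let $\Gamma$ act by isometries on a Hadamard space $Y$ with $\asrk(Y)<\infty$. Then exactly one of the following holds:
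\begin{enumerate}
 \item The action has almost fixed points and fixes a point of $Y\cup\partial Y$.
 \item The orbit maps are quasi-isometric embeddings. In this case
 \[
  \asrk(Y)\geq n\qquad\text{and}\qquad\gdim(Y)\geq\dim X.
 \]
\end{enumerate}
\end{thm}

Both bounds are attained for $Y=X$. Points at infinity cannot be omitted in (1): the warped product $\R\times_{e^t}X$ is a $\CAT(-1)$-space \cite{AB}, so it has asymptotic rank $1$, and $\Gamma$ fixes none of its points. For polyhedral complexes this phenomenon does not occur.

\begin{cor}\label{cor:complex}
Let $Y$ be a $\CAT(0)$ piecewise Euclidean or piecewise hyperbolic complex with finitely many isometry types of cells. Every action of $\Gamma$ on $Y$ by cellular isometries either fixes a point of $Y$ or has quasi-isometrically embedded orbits. If $\dim Y<\dim X$ then it fixes a point of $Y$.
\end{cor}

The complex need not be locally finite. Farb \cite{Farb} says that a group has property ${\rm FA}_d$ if all its actions on such complexes of dimension $d$ have a fixed point, and he conjectured that lattices of rank $n$ have property ${\rm FA}_{n-1}$. Fr\k{a}czyk and Lowe \cite{FL} proved ${\rm FA}_{\lfloor m/8\rfloor-1}$ for cocompact lattices in $\SL_m(\R)$. Recently Bader, Bader, Bader and Sauer \cite{BBBS} derived fixed point properties from the vanishing of cohomology with $L^p$-coefficients below the rank, and we do not claim the range $\dim Y<n$ of the corollary as new. For real groups the corollary goes far beyond the rank. Cocompact lattices in $\SL_m(\R)$, for which the conjecture predicts ${\rm FA}_{m-2}$, have property ${\rm FA}_d$ for $d=m(m+1)/2-2$.

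A further consequence of Theorem~\ref{thm:dichotomy} is:

\begin{cor}\label{cor:groups}
Every homomorphism from $\Gamma$ to a $\CAT(0)$ group has finite image or is a quasi-isometric embedding.
\end{cor}

Earlier superrigidity theorems for non-positively curved targets restrict either the target or the lattice. Harmonic maps give complete results for smooth targets \cite{MSY,JY} and for Euclidean buildings \cite{GS}, and they give fixed point theorems under conditions on the tangent cones \cite{IN}. General Hadamard spaces were treated for irreducible lattices in products \cite{Monod,GKM}, and proper ones for certain non-uniform lattices such as $\SL_m(\Z)$ \cite{CM}. Haettel \cite{Haettel} proved that higher rank lattices act elementarily on Gromov hyperbolic spaces, which have asymptotic rank at most $1$. None of these results covers a cocompact lattice in a simple group acting on an arbitrary singular Hadamard space.

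Our results concern the large scale only, and we do not treat non-uniform lattices. In particular, we leave the following open.

\medskip
\noindent{\bf Problem:} Suppose that $\lambda>0$, that $\asrk(Y)<\infty$, and that $\Gamma$ fixes no point of $\partial Y$. Does $Y$ contain an invariant isometric copy of $(X,\lambda d)$?
\medskip

Our use of rescaling to bound the asymptotic rank follows Wenger's proof of the sub-Euclidean isoperimetric inequality \cite{Wenger}. He assumes that an estimate fails along a sequence of cycles, replaces these by `thick' cycles which do not degenerate, rescales each by its own size, and reads off the rank from the limit. (Bensaid \cite{Bensaid} used that inequality to obstruct coarse embeddings of $X$.) We rescale the images in $Y$ of flats of $X$, after random perturbation along root groups. By the subadditive ergodic theorem almost every flat converges, after rescaling, to a Euclidean space in an asymptotic cone of $Y$. The difficulty is to pass from almost every flat to every flat. We remove the randomness one root at a time, using the convexity of the metric in the limit at each step. Averaging along root groups also appears in the work of Brown, Fisher and Hurtado \cite{BFH}, where it is combined with Ratner's theorems; we need only exponential mixing. The dichotomy between positive and vanishing drift is used in \cite{Haettel} as well.

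\section{Preliminaries}\label{sec:prelim}

This section collects the known results on which the proofs rely.

\subsection{Hadamard spaces}\label{sec:hadamard}
We refer to \cite{BH} for the following facts. Ultralimits of Hadamard spaces are Hadamard spaces, and local geodesics are geodesics. The distance between two constant speed geodesic rays is a convex function of the parameter, hence non-increasing if it is bounded. Bounded sets have circumcenters. The union of the lines parallel to a given line is closed and convex and splits as $\R\times Y_1$. If two asymptotic rays make angles at least $\pi/2$ with the segment joining their initial points, then they bound a flat rectangular half-strip \cite[II.9.3]{BH}. Any four points satisfy
\begin{equation}\label{eq:quad}
 d(y_1,y_3)^2+d(y_2,y_4)^2\leq d(y_1,y_2)^2+d(y_2,y_3)^2+d(y_3,y_4)^2+d(y_4,y_1)^2.
\end{equation}
Finitely supported probability measures have barycenters. These depend in a $1$-Lipschitz way on the measure for the Wasserstein $1$-distance, and they satisfy Jensen's inequality for continuous convex functions \cite{Sturm}.

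By \cite{Kleiner,Wenger}, the asymptotic rank of a Hadamard space $Y$ is the supremum of the geometric dimensions of its asymptotic cones, called the telescopic dimension in \cite{CL}. It is finite if $Y$ is proper and cocompact. Ultralimits do not increase the geometric dimension \cite{Lytchak}, so $\asrk(Y)\leq\gdim(Y)$. We will use the following result of Caprace and Lytchak \cite[Proposition 1.8]{CL}.

\begin{thm}\label{thm:CL}
Let a group act by isometries on a Hadamard space $Y$ with $\asrk(Y)<\infty$. If no point of $\partial Y$ is fixed, then there is a minimal non-empty closed convex invariant subset.
\end{thm}

Two further properties follow from the definition. If $Y'$ embeds isometrically in an ultralimit of pointed copies of $Y$, then $\asrk(Y')\leq\asrk(Y)$, because finite subsets of $Y'$ can be approximated by finite subsets of $Y$. Moreover $\asrk(Y'\times[0,\infty))\geq\asrk(Y')+1$.

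\subsection{Metric derivatives}\label{sec:md}
Let $\varphi$ be a Lipschitz map from a Euclidean space to a metric space. By Kirchheim's theorem \cite{Kirchheim}, for almost every $z$ there is a seminorm $\md\varphi_z$ with
\[
 d(\varphi(z+a),\varphi(z+b))=\md\varphi_z(a-b)+o(|a|+|b|).
\]
If $\md\varphi_z\leq\lambda|\cdot|$ for almost every $z$ in a convex set with non-empty interior, then $\varphi$ is $\lambda$-Lipschitz on that set.

Suppose a seminorm satisfies
\begin{equation}\label{eq:par}
 \|a+b\|^2+\|a-b\|^2\leq 2\|a\|^2+2\|b\|^2\qquad\text{for all $a,b$.}
\end{equation}
Substituting $a+b$ and $a-b$ for $a$ and $b$ gives the reverse inequality, so $\|\cdot\|^2$ is a quadratic form. By \eqref{eq:quad} this applies to $\md\varphi_z$ whenever the target is a Hadamard space.

We say that $\varphi$ is $\lambda$-homothetic on a set $A$ if $d(\varphi(a),\varphi(b))=\lambda|a-b|$ for all $a,b\in A$. The value $\lambda=0$ is allowed.

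\subsection{Flats and root groups}\label{sec:roots}
For the facts below see \cite[\S\S20, 21]{Borel}, \cite[Chapter I]{Margulis} and \cite{Tits}. Fix a maximal $k$-split torus and a flat $E\subset X$ on which it acts by translations. The limit in \eqref{eq:main} does not depend on $o$, so we take $o\in E$ and view $E$ as a Euclidean vector space with origin $o$. We write $E_r$ for the closed ball of radius $r$ about $o$ in $E$, and $|g|:=d(o,go)$ for $g\in G$.

Evaluating the cocharacters of the torus at a fixed element of $k^\times$ of absolute value $\neq 1$ gives a subgroup $\{s_a:a\in\Lambda\}$ of $G$. Here $\Lambda\subset E$ is a lattice and $s_a$ translates $E$ by $a$. For any $x,x'\in X$ there is $g\in G$ such that $x,x'\in gE$ and $d(go,x)$ is bounded by a constant.

Let $\Phi$ be the set of indivisible relative roots. We regard $\alpha\in\Phi$ as the linear form on $E$ given by $\alpha(a)=-\log|\alpha(s_a)|$ for $a\in\Lambda$. Its root group $U_\alpha$ includes the group of $2\alpha$ if $2\alpha$ is a root. The walls $\ker\alpha$ are rational with respect to $\Lambda$ and cut $E$ into closed Weyl chambers. The Weyl group $W$ acts irreducibly on $E$, and every $w\in W$ has a representative $\dot w\in G$ with $\dot ws_a\dot w^{-1}=s_{wa}$ for all $a\in\Lambda$.

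For two chambers $C,D$ define
\[
 \Psi=\Psi(C,D):=\{\alpha\in\Phi:\alpha\geq0\text{ on }C\cup D\}
\]
and
\[
 K_\Psi:=\{a\in E:\alpha(a)\geq 0\text{ for all }\alpha\in\Psi\}.
\]
The group $U_\Psi$ generated by the $U_\alpha$, $\alpha\in\Psi$, is closed, unimodular and normalized by the $s_a$. Let $m_\Psi$ be a Haar measure on it. If $D=-C$ then $\Psi=\emptyset$, $K_\Psi=E$, and $U_\Psi$ is trivial. We need three properties.
\begin{enumerate}
 \item[(G1)] If $B\subset U_\Psi$ is compact, then the union of the sets $s_aBs_a^{-1}$, $a\in\Lambda\cap K_\Psi$, is relatively compact.
 \item[(G2)] The elements of a compact subset of $U_\beta$ move the points of $\ker\beta$ by a uniformly bounded amount.
 \item[(G3)] If $\Psi$ and $\Psi'=\Psi\sqcup\{\beta\}$ are both of the above form, then multiplication $U_\Psi\times U_\beta\to U_{\Psi'}$ is a homeomorphism which maps a product of Haar measures to a Haar measure.
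\end{enumerate}

Realize $G$ as a closed subgroup of some $\SL_l(k)$ in such a way that the torus is diagonal. For $\rho>0$ let $V_\rho$ be the set of $v\in G$ for which all entries of $v-1$ have absolute value at most $e^{-\rho}$. The entries of $g^{\pm1}$ grow at most exponentially in $|g|$. This gives:
\begin{enumerate}
 \item[(G4)] There are $c_0,C_0>0$ such that for all $\rho\geq1$ the elements of $V_{\rho/2}$ move the points of $E_{c_0\rho}$ by at most $C_0$. If $B\subset G$ is compact and $\rho$ is large, then $u^{-1}V_\rho u\subset V_{\rho/2}$ for all $u\in B$.
\end{enumerate}

Finally, let $C$ and $D$ be distinct chambers with a common facet, and let $q\in\Lambda$ lie in the relative interior of this facet. Note that $q\neq0$ because $n\geq2$. Then $\Psi(C,D)=\{\alpha:\alpha(q)>0\}$, and $U_\Psi$ is the unipotent radical of a parabolic subgroup. If $P$ is the opposite parabolic subgroup, then multiplication $U_\Psi\times P\to G$ is an analytic isomorphism onto an open set. For $m\geq0$ the map $v\mapsto s_{mq}^{-1}vs_{mq}$ does not increase the absolute value of any entry of $v-1$ when $v\in P$. Therefore:
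\begin{enumerate}
 \item[(G5)] For large $\rho$ every $v\in V_\rho$ can be written as $v=v^+v^-$, with $v^+\in U_\Psi\cap V_{\rho/2}$ and $s_{mq}^{-1}v^-s_{mq}\in V_{\rho/2}$ for all integers $m\geq0$.
\end{enumerate}

\subsection{Exponential mixing}
Let $\mu$ be the invariant probability measure on the compact space $\Omega:=\Gamma\backslash G$. Matrix coefficients of $L^2_0(\Omega)$ decay exponentially. More precisely, there are $\kappa,C>0$ such that
\begin{equation}\label{eq:decay}
 \Big|\int_\Omega F_1(x)F_2(xh)\,d\mu(x)-\int_\Omega F_1\,d\mu\int_\Omega F_2\,d\mu\Big|\leq Ce^{-\kappa|h|}\,\mathcal S(F_1)\,\mathcal S(F_2)
\end{equation}
for all $h\in G$. If $k$ is archimedean, the $F_i$ are smooth and $\mathcal S$ is a fixed Sobolev norm \cite{KS,KM}. Otherwise the $F_i$ are locally constant, and $\mathcal S(F)$ is $\|F\|_2$ times the square root of the dimension of the span of the translates of $F$ under a fixed good maximal compact subgroup \cite{Oh}. In particular $s_a$ acts ergodically on $\Omega$ for every $a\neq0$.

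We use \eqref{eq:decay} in the following form.

\begin{lem}\label{lem:mixing}
There are $N,C>0$ and probability measures $\chi_\rho$ on $V_\rho$, $\rho\geq1$, such that for all Borel sets $Z\subset\Omega$ and all $g,h\in G$
\[
 (\chi_\rho\times\chi_\rho)\{(v,v'):\Gamma gvhv'\in Z\}\leq\mu(Z)+Ce^{N\rho-\kappa|h|}.
\]
\end{lem}

\begin{proof}
If $k$ is archimedean, let $\chi_\rho$ have a smooth density obtained by rescaling a bump function in exponential coordinates. Otherwise let $\chi_\rho$ be the normalized Haar measure of the compact open subgroup $V_\rho$. Let $F_1$ be the density of the image of $\chi_\rho$ under $v\mapsto\Gamma gv$, and let $F_2(x):=\chi_\rho\{v':xv'\in Z\}$. The left-hand side equals $\int F_1(x)F_2(xh)\,d\mu(x)$, and we have $\int F_1=1$ and $\int F_2=\mu(Z)$. Both $\mathcal S(F_1)$ and $\mathcal S(F_2)$ grow at most exponentially in $\rho$, uniformly in $Z$ and, since $\Omega$ is compact, in $g$. Now apply \eqref{eq:decay}.
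\end{proof}

\section{Basic properties of the stretch factor}\label{sec:stretch}

In this and the next two sections $\Gamma$ acts by isometries on a Hadamard space $Y$. Fix $y\in Y$ and a Lipschitz function $\eta\geq0$ on $X$ with bounded support such that $\sum_\gamma\eta(\gamma^{-1}x)=1$ for all $x$. Let $f(x)$ be the barycenter of $\sum_\gamma\eta(\gamma^{-1}x)\delta_{\gamma y}$. Then $f\colon X\to Y$ is $\Gamma$-equivariant and $L$-Lipschitz for some $L$.

For $g\in G$ and a bounded set $A\subset E$ we define the defect
\[
 \Delta(g,A):=\sup_{a,b\in A}\big|\,d(f(ga),f(gb))-\lambda|a-b|\,\big|,
\]
where $\lambda$ is the number provided by the next proposition. As a function of $g$ it is continuous and descends to $\Omega$.

\begin{prop}\label{prop:shape}
There exists $\lambda\in[0,L]$ such that $r^{-1}\Delta(\cdot,E_r)\to0$ in measure on $\Omega$ as $r\to\infty$.
\end{prop}

\begin{proof}
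For $a\in\Lambda$ consider the function $D_a(g):=d(f(go),f(gs_ao))$ on $\Omega$. It satisfies
\[
 D_a\leq L|a|,\qquad D_{-a}(gs_a)=D_a(g),\qquad D_{a+b}(g)\leq D_a(g)+D_b(gs_a).
\]
By ergodicity and Kingman's theorem \cite{Kingman}, $D_{ma}/m$ converges almost everywhere to the constant
\[
 \|a\|:=\lim_{m\to\infty}\frac1m\int_\Omega D_{ma}\,d\mu.
\]
The three relations show that $\|\cdot\|$ extends to a seminorm on $E$ which is bounded by $L|\cdot|$. It is $W$-invariant, because $|D_{wa}(g)-D_a(g\dot w)|\leq 2L|\dot w|$. Since $\mu$ is invariant, for all $a,b\in\Lambda$
\begin{equation}\label{eq:inmeasure}
 \tfrac1m\,d\big(f(g(ma)),f(g(mb))\big)=\tfrac1m D_{m(b-a)}(gs_{ma})\longrightarrow\|a-b\|
\end{equation}
in measure. Applying \eqref{eq:quad} to the images of $0$, $ma$, $m(a+b)$, $mb$ gives \eqref{eq:par}. Thus $\|\cdot\|^2$ is a $W$-invariant quadratic form, and by irreducibility $\|\cdot\|=\lambda|\cdot|$ for some $\lambda\in[0,L]$.

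Given $\varepsilon>0$, choose $l\in\N$ and a finite set $A\subset\Lambda$ such that $A/l$ is an $\varepsilon$-net in $E_1$. Put $m=\lfloor r/l\rfloor$. For large $r$ the set $mA$ is a $2\varepsilon r$-net in $E_r$, so
\[
 \Delta(g,E_r)\leq\Delta(g,mA)+8L\varepsilon r.
\]
By \eqref{eq:inmeasure} we have $r^{-1}\Delta(\cdot,mA)\to0$ in measure, and the claim follows.
\end{proof}

The following properties of the defect will be used without comment. We have $\Delta(gs_a,A)=\Delta(g,a+A)$ for $a\in\Lambda$. If $h\in G$ moves the points of $A$ by at most $t$, then $|\Delta(gh,A)-\Delta(g,A)|\leq2Lt$. If $A$ and $A'$ have Hausdorff distance at most $t$, then $|\Delta(g,A)-\Delta(g,A')|\leq4Lt$.

We next show that a very small random perturbation of an arbitrary flat has small defect far away.

\begin{prop}\label{prop:far}
There exists $c\in(0,c_0]$ such that for every $\varepsilon>0$
\[
 \lim_{\rho\to\infty}\ \sup_{g\in G,\ |h|\geq\rho/c}\ \chi_\rho\{v:\Delta(gvh,E_{c\rho})>\varepsilon\rho\}=0.
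\]
\end{prop}

\begin{proof}
Choose $c\leq c_0$ with $\kappa/c>N$ and let $Z_\rho\subset\Omega$ be the set on which $\Delta(\cdot,E_{c\rho})>\varepsilon\rho/2$. Then $\mu(Z_\rho)\to0$ by Proposition~\ref{prop:shape}. Suppose that $\rho$ is large and $\Delta(gvh,E_{c\rho})>\varepsilon\rho$. By (G4) we have $\Gamma gvhv'\in Z_\rho$ for all $v'\in V_\rho$. Hence, by Lemma~\ref{lem:mixing}, the measure in question is at most $\mu(Z_\rho)+Ce^{(N-\kappa/c)\rho}$.
\end{proof}

\section{A rescaling theorem for random flats}\label{sec:random}

Throughout this section $\Psi=\Psi(C,D)$ for two chambers $C,D$. The following notion measures how much randomness is needed to make the defect small.

\begin{defn}
A bounded set $A\subset E$ is called $\Psi$-regular if for every compact set $B\subset U_\Psi$ and every $\varepsilon>0$
\[
 \lim_{r\to\infty}\ \sup_{g\in G}\ m_\Psi\{u\in B:\Delta(gu,rA)>\varepsilon r\}=0.
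\]
\end{defn}

Subsets and positive multiples of $\Psi$-regular sets are $\Psi$-regular. The main ingredient in the proof of Theorem~\ref{thm:main} is the following.

\begin{thm}\label{thm:regular}
If $C\neq D$, then every bounded subset of $K_\Psi$ is $\Psi$-regular.
\end{thm}

Here we prove two lemmas and the case of adjacent chambers. The general case is proved in Section~\ref{sec:proof}.

\begin{lem}\label{lem:translate}
If $A$ is $\Psi$-regular and $p\in K_\Psi$, then $p+A$ is $\Psi$-regular.
\end{lem}

\begin{proof}
Let $B\subset U_\Psi$ be compact and let $B_0\subset U_\Psi$ be a compact neighborhood of the identity. By (G1) there is a compact set $B_1\subset U_\Psi$ which contains $s_aB_0s_a^{-1}$ for all $a\in\Lambda\cap K_\Psi$. Since $K_\Psi$ is a rational cone with non-empty interior, we can choose $p_r\in\Lambda\cap K_\Psi$ at bounded distance from $rp$. Write $s=s_{p_r}$ and
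\[
 Z:=\{u\in B:\Delta(gu,p_r+rA)>\varepsilon r\}.
\]
For $w\in B_0$, right invariance gives
\[
 m_\Psi(Z)=m_\Psi\{u\in BB_1^{-1}:usws^{-1}\in Z\}.
\]
If $usws^{-1}\in Z$ then $\Delta(gusw,rA)>\varepsilon r$. Integrating over $w\in B_0$ and using Fubini's theorem, we obtain
\[
 m_\Psi(Z)\,m_\Psi(B_0)\leq m_\Psi(BB_1^{-1})\,\sup_{g'\in G}m_\Psi\{w\in B_0:\Delta(g'w,rA)>\varepsilon r\}.
\]
The right-hand side does not depend on $g$ and tends to $0$. Replacing $p_r$ by $rp$ changes the defect by a bounded amount.
\end{proof}

\begin{lem}\label{lem:remove}
Let $\Psi$ and $\Psi'=\Psi\sqcup\{\beta\}$ be as in {\rm (G3)}. If $A\subset\ker\beta$ is $\Psi'$-regular, then $A$ is $\Psi$-regular.
\end{lem}

\begin{proof}
Let $B\subset U_\Psi$ be compact and let $B_\beta\subset U_\beta$ be a compact neighborhood of the identity. By (G2), $|\Delta(guz,rA)-\Delta(gu,rA)|$ is bounded independently of $g$, $u$, $r$ and $z\in B_\beta$. For large $r$ we therefore have
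\[
 \{u\in B:\Delta(gu,rA)>2\varepsilon r\}\cdot B_\beta\subset\{u'\in BB_\beta:\Delta(gu',rA)>\varepsilon r\}.
\]
By (G3), the $m_{\Psi'}$-measure of the set on the left is a fixed positive multiple of the $m_\Psi$-measure of its first factor.
\end{proof}

We now describe the passage to the limit. Fix a non-principal ultrafilter $\omega$ on $\N$. Given $r_j\to\infty$ and $g_j\in G$, let $Y_\omega$ be the ultralimit of the pointed spaces $(Y,r_j^{-1}d,f(g_jo))$ and define
\[
 \varphi\colon E\to Y_\omega,\qquad\varphi(a):=\big(f(g_j(r_ja))\big)_j.
\]
We call $\varphi$ the limit map of $(g_j,r_j)$. It is an $L$-Lipschitz map into a Hadamard space. Bounded subsets of $E$ are totally bounded, so $\varphi$ is $\lambda$-homothetic on a bounded set $A$ if and only if $\lim_\omega r_j^{-1}\Delta(g_j,r_jA)=0$.

The $g_j$ will be chosen by a diagonal argument. Let $(Q_j,\nu_j)$ be measure spaces and let $Z_j\subset Q_j$ satisfy $\nu_j(Z_j)\geq\delta>0$. Suppose that for each $i\in\N$ we are given sets $N_{i,j}\subset Q_j$ with $\nu_j(N_{i,j})\to0$ as $j\to\infty$. Then
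\begin{equation}\label{eq:select}
 \text{there are $z_j\in Z_j$ such that, for each $i$, $z_j\notin N_{i,j}$ for all large $j$.}
\end{equation}
Indeed, if $i_j\to\infty$ slowly enough, then the union of the $N_{i,j}$ with $i\leq i_j$ has measure less than $\delta$.

\begin{prop}\label{prop:adjacent}
Theorem~\ref{thm:regular} holds if $C$ and $D$ have a common facet.
\end{prop}

\begin{proof}
Let $q$ be as in (G5) and $c$ as in Proposition~\ref{prop:far}. We first show that the ball $q+E_{c^2|q|}$ is $\Psi$-regular; this is the thickening argument of Margulis, compare \cite{KM}. Let $B\subset U_\Psi$ be compact and put $B_0:=U_\Psi\cap V_1$. For large $r$ set
\[
 m:=\lfloor r\rfloor,\qquad h:=s_{mq},\qquad\rho:=cm|q|,
\]
so that $|h|=\rho/c$. The sets $mq+E_{c\rho}$ and $r(q+E_{c^2|q|})$ have bounded Hausdorff distance. It is therefore enough to show that the measure of
\[
 Z:=\{u\in B:\Delta(guh,E_{c\rho})>2\varepsilon\rho\}
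\]
tends to $0$, uniformly in $g$.

Write $v\in V_\rho$ as $v=v^+v^-$ according to (G5). Then $guvh=guv^+h\,(h^{-1}v^-h)$, and by (G4) the last factor moves the points of $E_{c\rho}$ by at most $C_0$. Hence, for large $r$,
\[
 m_\Psi(Z)=m_\Psi\{u:uv^+\in Z\}\leq m_\Psi\{u\in BB_0^{-1}:\Delta(guvh,E_{c\rho})>\varepsilon\rho\}.
\]
We integrate over $v$ with respect to $\chi_\rho$ and apply Proposition~\ref{prop:far} with $gu$ in place of $g$. This gives $m_\Psi(Z)\to0$ uniformly in $g$.

By Lemma~\ref{lem:translate}, all balls $p+tq+E_{tc^2|q|}$ with $p\in K_\Psi$ and $t>0$ are $\Psi$-regular. Every interior point of $K_\Psi$ is the center of such a ball. So the interior of $K_\Psi$ is covered by the interiors of countably many $\Psi$-regular balls $A_i$.

Suppose that $A:=K_\Psi\cap E_1$ is not $\Psi$-regular. Then there are a compact set $B\subset U_\Psi$, numbers $\varepsilon,\delta>0$, and sequences $r_j\to\infty$ and $g_j\in G$ such that
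\begin{equation}\label{eq:bad}
 Z_j:=\{u\in B:\Delta(g_ju,r_jA)>\varepsilon r_j\}\qquad\text{satisfies}\qquad m_\Psi(Z_j)\geq\delta.
\end{equation}
Apply \eqref{eq:select} to the sets $\{u\in B:\Delta(g_ju,r_jA_i)>r_j/l\}$, where $i,l\in\N$. We obtain $u_j\in Z_j$ such that the limit map $\varphi$ of $(g_ju_j,r_j)$ is $\lambda$-homothetic on every $A_i$. Thus $\varphi$ maps each segment in the interior of $K_\Psi$ to a local geodesic of speed $\lambda$, which is a geodesic. By continuity $\varphi$ is $\lambda$-homothetic on $K_\Psi$. This contradicts $u_j\in Z_j$. Hence $A$ is $\Psi$-regular, and so is every bounded subset of $K_\Psi$.
\end{proof}

\section{The asymptotic geometry of orbits}\label{sec:proof}

In this section we prove Theorem~\ref{thm:regular} and deduce Theorem~\ref{thm:main}. We start with a lemma which isolates the use of non-positive curvature.

\begin{lem}\label{lem:rigid}
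Let $\varphi$ be a Lipschitz map from $E$ to a Hadamard space and let $K\subset E$ be a closed convex cone with non-empty interior. Let $H_1\neq H_2$ be linear hyperplanes such that $K\cap H_i$ spans $H_i$. Suppose that $\varphi$ is $\lambda$-homothetic
\begin{enumerate}
 \item on $p+(K\cap H_i)$, for all $p\in K$ and $i=1,2$;
 \item on $q+E_1$, for some $q\in K\cap H_1$.
\end{enumerate}
Then $\varphi$ is $\lambda$-homothetic on $K\cap E_1$.
\end{lem}

\begin{proof}
Let $a,b\in K\cap E_1$. By (1), the curves $t\mapsto\varphi(a+tq)$ and $t\mapsto\varphi(b+tq)$, $t\geq0$, are geodesic rays of constant speed, possibly constant. They stay at bounded distance from each other because $\varphi$ is Lipschitz, so their distance is non-increasing. Together with (2) this gives
\begin{equation}\label{eq:lower}
 d(\varphi(a),\varphi(b))\geq d(\varphi(a+q),\varphi(b+q))=\lambda|a-b|.
\end{equation}

Let $z$ be an interior point of $K\cap E_1$ at which $\md\varphi_z$ exists. By Section~\ref{sec:md},
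\[
 Q:=(\md\varphi_z)^2-\lambda^2|\cdot|^2
\]
is a quadratic form, and by \eqref{eq:lower} it is positive semidefinite. Its zero set is therefore a linear subspace. By (1) with $p=z$ this subspace contains $K\cap H_1$ and $K\cap H_2$, and hence $H_1+H_2=E$. Thus $\md\varphi_z=\lambda|\cdot|$ for almost every $z\in K\cap E_1$, so $\varphi$ is $\lambda$-Lipschitz on this set. In view of \eqref{eq:lower} the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
We use induction on the number $l$ of walls separating $C$ from $D$. The case $l=1$ is Proposition~\ref{prop:adjacent}. Let $l\geq2$ and choose a minimal gallery $C=C_0,C_1,\dots,C_l=D$. Let $H_1$ be the wall between $C_0$ and $C_1$, and $H_2$ the wall between $C_{l-1}$ and $C_l$. A minimal gallery crosses each separating wall once and crosses no other wall. Therefore $H_1\neq H_2$, and
\[
 \Psi_1:=\Psi(C_1,D)=\Psi\sqcup\{\beta_1\},\qquad\Psi_2:=\Psi(C,C_{l-1})=\Psi\sqcup\{\beta_2\}
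\]
for roots $\beta_i$ with $\ker\beta_i=H_i$. The set $K_\Psi\cap H_i$ contains a facet of $C$ or of $D$, so it spans $H_i$. It is contained in $K_{\Psi_i}$, so its bounded subsets are $\Psi_i$-regular by the induction hypothesis. By Lemmas~\ref{lem:remove} and \ref{lem:translate} the sets
\begin{equation}\label{eq:sets}
 p+(K_\Psi\cap H_i\cap E_R),\qquad p\in K_\Psi,\quad R\in\N,\quad i=1,2,
\end{equation}
are $\Psi$-regular.

Suppose that $A:=K_\Psi\cap E_1$ is not $\Psi$-regular, and choose $B$, $\varepsilon$, $\delta$, $r_j$, $g_j$ and $Z_j$ as in \eqref{eq:bad}. Let $c$ be as in Proposition~\ref{prop:far} and put $\rho_j:=r_j/c$. Since $n\geq2$, there is $q\in K_\Psi\cap H_1$ with $|q|\geq2/c^2$. Choose $a_j\in\Lambda$ at bounded distance from $r_jq$.

We perturb $g_ju$ to $g_jvu$, where $(v,u)$ ranges over $V_{\rho_j}\times B$ with the measure $\chi_{\rho_j}\times m_\Psi$. This perturbation has three properties.

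(a) We have $g_jvu=g_ju\,(u^{-1}vu)$. By (G4), for large $j$ the element $u^{-1}vu$ moves the points of $E_{r_j}$ by at most $C_0$. Hence for large $j$
\[
 \Delta(g_jvu,r_jA)>\varepsilon r_j/2\qquad\text{for all $(v,u)\in V_{\rho_j}\times Z_j$.}
\]

(b) Let $A'$ be one of the sets \eqref{eq:sets} and let $\varepsilon'>0$. The measure of the set of $(v,u)$ with $\Delta(g_jvu,r_jA')>\varepsilon'r_j$ tends to $0$. To see this, fix $v$, use the $\Psi$-regularity of $A'$ with $g=g_jv$, and integrate over $v$.

(c) For every $\varepsilon'>0$, the measure of the set of $(v,u)$ with
\[
 \Delta(g_jvu,a_j+E_{r_j})>\varepsilon'r_j
\]
tends to $0$. Indeed, this defect equals $\Delta(g_jvh,E_{c\rho_j})$ with $h=us_{a_j}$. For large $j$ and all $u\in B$ we have $|h|\geq r_j/c^2=\rho_j/c$. So we may fix $u$, apply Proposition~\ref{prop:far}, and integrate over $u$.

Now let $p$ in \eqref{eq:sets} range over a countable dense subset of $K_\Psi$, and let $1/\varepsilon'$ range over $\N$. By \eqref{eq:select} there are $(v_j,u_j)\in V_{\rho_j}\times Z_j$ which eventually avoid each of the countably many exceptional sets in (b) and (c). Let $\varphi$ be the limit map of $(g_jv_ju_j,r_j)$. By (b) and continuity, $\varphi$ satisfies condition (1) of Lemma~\ref{lem:rigid} with $K=K_\Psi$. By (c) it satisfies condition (2). Hence $\varphi$ is $\lambda$-homothetic on $A$, which contradicts (a).
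\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:regular} to a pair of opposite chambers. Then $U_\Psi$ is trivial and $K_\Psi=E$, so the regularity of $E_1$ means that
\begin{equation}\label{eq:uniform}
 \lim_{r\to\infty}\ \frac1r\,\sup_{g\in G}\Delta(g,E_r)=0.
\end{equation}
There is a constant $C$ such that any two points $x,x'\in X$ lie in $gE_r$ for some $g\in G$, where $r=d(x,x')+C$. Therefore
\[
 d(f(x),f(x'))=\lambda\,d(x,x')+o(d(x,x'))
\]
uniformly as $d(x,x')\to\infty$. Taking $x=o$ and $x'=\gamma o$ gives \eqref{eq:main} for the point $f(o)$, and hence for every point of $Y$. In a Hadamard space the translation length of $\gamma$ is $\lim_{m}d(y,\gamma^my)/m$, which gives the last assertion.
\end{proof}

\section{Sublinear actions and the asymptotic rank}\label{sec:sublinear}

An isometric action of a finitely generated group is called sublinear if $d(y,\gamma y)$ grows sublinearly in the word length of $\gamma$. This does not depend on $y$. Izeki \cite{Izeki} proved a deeper theorem on actions for which a random walk has vanishing drift, and the next proposition can be derived from it. We include a short direct proof.

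\begin{prop}\label{prop:sublinear}
A sublinear action of a finitely generated group $H$ on a Hadamard space $Y$ with $\asrk(Y)<\infty$ fixes a point of $Y\cup\partial Y$ and has almost fixed points.
\end{prop}

\begin{proof}
Suppose first that no point of $Y\cup\partial Y$ is fixed. By Theorem~\ref{thm:CL} we may assume that $Y$ is minimal. Then $Y$ is the closed convex hull of an orbit $Hy$, and in particular it is separable. This orbit is unbounded, since otherwise its circumcenter would be fixed.

Let $S$ be a finite symmetric generating set containing the identity, and let $R(m):=\max_{\gamma\in S^m}d(y,\gamma y)$. Then $R(m)\to\infty$ and $R(m)/m\to0$. So for each $j$ there is $m\geq j$ with $R(m+j)\leq R(m)+1/j$. Choose $z_j\in S^my$ with $d(y,z_j)=R(m)$. For $\gamma\in S^j$ we have
\[
 d(\gamma y,z_j)=d(y,\gamma^{-1}z_j)\leq d(y,z_j)+1/j.
\]
The convex $1$-Lipschitz function $b:=\lim_\omega\big(d(\cdot,z_j)-d(y,z_j)\big)$ thus satisfies $b\leq0$ on $Hy$, and hence on $Y$.

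The function $x\mapsto\sup_\gamma b(\gamma x)$ is convex, continuous and invariant, and it vanishes at $y$. By minimality it vanishes identically. Let $x_1,\dots,x_l\in Y$ and let $x$ be their barycenter. For $\varepsilon>0$ choose $\gamma$ with $b(\gamma x)>-\varepsilon/l$. Jensen's inequality and $b\leq0$ give $-\varepsilon<b(\gamma x_i)\leq0$ for all $i$. For suitable large $j$ the distances from $\gamma^{-1}z_j$ to the $x_i$ therefore differ by less than $\varepsilon$. Since $Y$ is separable, we obtain points $z'_j\in Y$ such that
\[
 d(y,z_j')\to\infty\qquad\text{and}\qquad d(x,z'_j)-d(y,z'_j)\to0\quad\text{for all $x\in Y$.}
\]

Regard $Y$ as a closed convex subset of the ultralimit $Y'$ of the constant sequence $(Y,d,y)$. For $x\in Y$ the segments $[x,z'_j]$ converge to a ray $c_x$ in $Y'$, and any two of these rays are asymptotic. The limit of the functions $d(\cdot,z'_j)-d(y,z'_j)$ is $1$-Lipschitz on $Y'$, vanishes on $Y$, and takes the value $-t$ at $c_x(t)$. Hence $x$ is the point of $Y$ nearest to $c_x(t)$, and so $c_x$ makes an angle at least $\pi/2$ with every segment $[x,x']\subset Y$. By Section~\ref{sec:hadamard}, any two of the rays bound a flat rectangular half-strip. Thus $(x,t)\mapsto c_x(t)$ is an isometric embedding of $Y\times[0,\infty)$ into $Y'$. It follows that $\asrk(Y)+1\leq\asrk(Y)$, which is absurd. This proves the first assertion.

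We prove the second by induction on $\asrk(Y)$. There is nothing to show if a point of $Y$ is fixed. This covers the case $\asrk(Y)=0$, in which $\partial Y$ is empty. Otherwise $H$ fixes the endpoint of a ray $c$, and $t\mapsto d(c(t),\gamma c(t))$ is non-increasing for each $\gamma$. Therefore $H$ acts sublinearly on the ultralimit $Y''$ of $(Y,d,c(j))$, and it maps the line $t\mapsto(c(j+t))_j$ to parallel lines with the same orientation. So $H$ preserves the parallel set $\R\times Y_1$ of this line together with its splitting, and it acts sublinearly on both factors. The action on $\R$ is by translations and is thus trivial. Since $\asrk(Y_1)+1\leq\asrk(Y)$, the induction hypothesis gives almost fixed points in $Y_1$. These are almost fixed points in $Y''$, and their representing sequences give almost fixed points in $Y$.
\end{proof}

\section{Lower bounds on the dimension and the proof of Theorem~\ref{thm:dichotomy}}\label{sec:dimension}

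Recall that $\gamma\mapsto\gamma o$ is a quasi-isometry from $\Gamma$ to $X$, because $\Gamma$ is cocompact.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $\lambda$ be the stretch factor. If $\lambda=0$ then the action is sublinear, and (1) holds by Proposition~\ref{prop:sublinear}. Conversely, almost fixed points force all translation lengths on $Y$ to vanish. As $\Gamma$ contains elements of positive translation length on $X$, (1) implies $\lambda=0$.

By \eqref{eq:main}, the orbit maps are quasi-isometric embeddings if and only if $\lambda>0$. It remains to prove the two inequalities in this case. By \eqref{eq:uniform} the spaces $(f(E_r),r^{-1}d)$ converge to a Euclidean $n$-ball of radius $\lambda$, so $\asrk(Y)\geq n$. If $k$ is non-archimedean, then $\dim X=n\leq\asrk(Y)\leq\gdim(Y)$.

Let $k$ be archimedean and let $\Gamma_0<\Gamma$ be a torsion-free subgroup of finite index, which exists by Selberg's lemma. Then $M:=\Gamma_0\backslash X$ is a closed manifold. For each $z\in Y$ and $R>0$ only finitely many $\gamma$ satisfy $d(z,\gamma z)\leq R$. Hence $\Gamma_0$ acts freely on $Y$ and the quotient map is a local isometry. The compact metric space $Z:=\Gamma_0\backslash f(X)$ is therefore a finite union of homeomorphic copies of compact subsets of $Y$. By the sum theorem of dimension theory, $\dim Z\leq\gdim(Y)$.

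Choose $R$ such that every point of $f(X)$ has distance less than $R$ from $\Gamma_0y$. For $z\in f(X)$ let $f'(z)\in X$ be the barycenter of the normalization of the finitely supported measure
\[
 \sum_{\gamma\in\Gamma_0}\max\{R-d(z,\gamma y),0\}\,\delta_{\gamma o}.
\]
The map $f'$ is continuous and $\Gamma_0$-equivariant, and the geodesic homotopy from $f'\circ f$ to the identity of $X$ is equivariant. Thus the identity of $M$ factors through $Z$ up to homotopy. It follows that the \v{C}ech cohomology of $Z$ with coefficients in $\Z/2$ is non-zero in degree $\dim M$. Hence $\dim X\leq\dim Z\leq\gdim(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
The complex $Y$ is complete \cite{BH} and satisfies $\asrk(Y)\leq\gdim(Y)=\dim Y<\infty$. By Theorem~\ref{thm:dichotomy} it is enough to show that an action with almost fixed points has a fixed point.

For a vertex $v$ of the barycentric subdivision of $Y$ let $t_v\colon Y\to[0,1]$ be the corresponding barycentric coordinate. Since there are finitely many isometry types of cells, the $t_v$ are $L'$-Lipschitz for a constant $L'$ independent of $v$. Choose $y\in Y$ which is moved less than $1/(L'(\dim Y+1))$ by each element $\gamma$ of a finite generating set. Choose $v$ with $t_v(y)\geq1/(\dim Y+1)$. Then $t_{\gamma v}(\gamma y)=t_v(y)$, and so $t_{\gamma v}(y)>0$. Thus $v$ and $\gamma v$ are vertices of a common simplex of the subdivision. They are barycenters of cells of the same dimension, so $\gamma v=v$.
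\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $H$ act properly and cocompactly by isometries on a proper Hadamard space $Y$, and let $\pi\colon\Gamma\to H$ be a homomorphism. Then $\asrk(Y)<\infty$ and Theorem~\ref{thm:dichotomy} applies. In case (2), $\pi$ is a quasi-isometric embedding. In case (1), let $y_j\in Y$ be points whose displacements under a finite generating set $S$ of $\Gamma$ tend to $0$. After passing to a subsequence, there are $h_j\in H$ such that $h_jy_j$ converges to a point $y$. By properness, after passing to a further subsequence, the elements $h_j\pi(\gamma)h_j^{-1}$, $\gamma\in S$, do not depend on $j$. They fix $y$, so $\pi(\Gamma)$ is conjugate into the finite stabilizer of $y$.
\end{proof}

\end{document}
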